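\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\VSP}{\operatorname{VSP}^{\circ}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{notaz}[thm]{Notation}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title[Canonical decompositions and heights]{Canonical decompositions of homogeneous polynomials and heights over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

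\begin{abstract}
A canonical decomposition writes a general homogeneous polynomial of degree $d$ in $n+1$ variables as a sum of powers of linear forms, with the set of summands depending rationally on the polynomial. Unique decompositions are canonical. When uniqueness fails, one may still hope for a canonical choice, perhaps with a few more summands. We prove that for $n\geq2$ and $d\geq100n$ every canonical decomposition exceeds the expected length by a factor greater than one that depends only on $n$. In the same range the minimal decompositions of a very general polynomial never move along a rational or elliptic curve. We also determine all degrees in which ternary forms have a canonical decomposition of minimal length.
\end{abstract}
\maketitle

\section*{Introduction}

Let $V=\C[y_0,\ldots,y_n]_d$ and $N=\dim V=\binom{n+d}{n}$. A decomposition of length $r$ of a form $F\in V$ is an expression
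\begin{equation}\label{eq:dec}
F=\lambda_1\ell_1^d+\ldots+\lambda_r\ell_r^d,
\end{equation}
where the $\lambda_b$ are nonzero scalars and the $\ell_b$ are pairwise non proportional linear forms. We identify it with its set of summands. By the Alexander--Hirschowitz theorem \cite{AH}, for $d\geq5$ the minimal length for a general form is $\lceil N/(n+1)\rceil$.

The classical problem is to find a canonical decomposition. The three famous solutions come from uniqueness:
\begin{itemize}
\item[-] binary forms of odd degree, by Sylvester,
\item[-] quaternary cubics, by Sylvester's Pentahedral Theorem,
\item[-] ternary quintics, by Hilbert, Richmond and Palatini.
\end{itemize}
Galuppi and Mella \cite[Theorem 1]{GM}, completing \cite{Me}, proved that in no other case with $d\geq2$ does a general form have a unique minimal decomposition. See \cite{COV} and \cite{MM2} for uniqueness in smaller rank and on other varieties.

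Uniqueness, however, is not necessary for a canonical choice. A quadric has infinitely many minimal decompositions, and completing the square selects one of them. Moreover one could accept a few more summands in exchange for a formula. This suggests the following definition. The \emph{generic form} is the form whose coefficients are the coordinate functions of $V$; it is defined over $\C(V)$. A \emph{canonical decomposition} is a decomposition of the generic form over $\overline{\C(V)}$ that is stable under the Galois group. Equivalently, it is a rational map that assigns to a general form one of its decompositions. The individual summands need not be rational. Any procedure that computes, for a general form, the equations of the points $[\ell_b]$ by field operations gives a canonical decomposition. The catalecticant method and its generalizations in \cite{OO} are procedures of this kind.

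Let $\rho(n,d)$ be the least length of a canonical decomposition. Our main result is that it stays away from the minimal length by a constant factor.

\begin{thm}\label{th:1}
Let $n\geq2$ and $d\geq100n$. Then
$$\left(1+\frac1{1000n^2}\right)\frac N{n+1}<\rho(n,d)\leq\left(1+\frac n{n+d}\right)\frac N2.$$
More precisely, a decomposition of the generic form whose length does not exceed the left hand side has at least $1+d/300$ Galois conjugates. In particular there is no canonical decomposition of minimal length.
\end{thm}

For fixed $n$ the lower bound exceeds the minimal length by a quantity of order $d^n$. The theorems on uniqueness exclude only the length $N/(n+1)$, when this is an integer.

Let $\VSP(F,r)\subset\Sym^r\p^n$ be the set of the configurations $\{[\ell_1],\ldots,[\ell_r]\}$ occurring in \eqref{eq:dec}. Its compactifications are the varieties of sums of powers. In low degree they include Fano varieties and K3 surfaces, \cite{Mu}, \cite{RS}, and many of them are rationally connected when $r$ is large, \cite{MM1}. Our method shows the opposite behaviour at the minimal length.

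\begin{thm}\label{th:2}
Let $n\geq2$, $d\geq100n$ and $r=\lceil N/(n+1)\rceil$. If the coefficients of $F\in V$ are algebraically independent over $\mathbb Q$, then $\VSP(F,r)$ contains no curve, complete or not, of geometric genus $0$ or $1$.
\end{thm}

In three variables we can treat every degree.

\begin{thm}\label{th:3}
Ternary forms of degree $d$ have a canonical decomposition of minimal length if and only if $d\in\{1,2,3,5\}$.
\end{thm}

The constants in Theorem~\ref{th:1} are not optimized. For $n\geq3$ we do not treat the range $d<100n$, where uniqueness is settled by \cite{GM}.

The proofs in \cite{Me} and \cite{GM} turn uniqueness into a Cremona transformation. A canonical decomposition is only a section of a map with positive dimensional fibers, so a different tool is needed. We restrict the section to a pencil of forms and differentiate \eqref{eq:dec} in all directions of $V$, in the spirit of the work of Ein \cite{Ein} and Voisin \cite{Vo} on general hypersurfaces. This produces a moving subspace $U\subset V$, and we estimate its height in two ways. Let $H$ be the total height of the points $[\ell_b]$ involved. Since $U$ is essentially cut out by the differentials of these points, its height is at most a small multiple of $dH$. Ramification is controlled here by a Reid--Tai type computation, familiar for symmetric products, \cite{AA}, \cite{CCR}. On the other hand, high powers of the coordinates of the points are eigenvalues of a matrix pencil on $U$, as in the eigenvalue methods for computing decompositions. This forces the height to be a larger multiple of $dH$.

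The main difficulty is that some summands may be in very special position and may have much larger height than the others. We set them aside by a submodularity argument, and we arrange that neither estimate involves their heights.

Section~\ref{sec:not} fixes the notation and reduces Theorems~\ref{th:1} and~\ref{th:2} to a height inequality. In section~\ref{sec:free} we select the summands to be used, and in section~\ref{sec:ind} we prove that they are independent from the others. Section~\ref{sec:height} contains the two estimates. In section~\ref{sec:ternary} we prove Theorem~\ref{th:3}.

\section{Notations and preliminaries}\label{sec:not}

We assume $n\geq2$. Put $V_j=\C[y_0,\ldots,y_n]_j$ and $N_j=\dim V_j$, so that $V=V_d$ and $N=N_d$.

\begin{notaz}
Let $k$ be an algebraically closed field of finite transcendence degree over $\C$. Let $\Gamma$ be a smooth projective curve over $k$ and $K=k(\Gamma)$. Let $L/K$ be a finite Galois extension, with group $G$ and curve $\Gamma'$. The stabilizer $G_w$ of a point $w\in\Gamma'$ is cyclic. We write $w$ also for the valuation at this point, normalized by $w(K^*)=\Z$, and we put $\nu_w=|G_w|/|G|$. Degrees of vector bundles on $\Gamma'$ are divided by $|G|$.

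For a nonzero vector $x\in L^M$ let $w(x)$ be the least valuation of its coordinates. The \emph{height} of $x$ is
$$h(x)=-\sum_w\nu_w\,w(x).$$
The height $h(U)$ of a subspace $U\subset L^M$ is that of its Pl\"ucker vector. It is the opposite of the degree of the subbundle of $\oo_{\Gamma'}^M$ with generic fiber $U$.
\end{notaz}

The height $h(x)$ depends only on the point $[x]$. It is nonnegative, and it vanishes exactly when $[x]$ is defined over $k$. We have $h(U+Lx)\leq h(U)+h(x)$. By Gauss' Lemma the height of a product of polynomials is the sum of their heights.

Let $\D$ be the sheaf of $\C$-derivations of $\oo_\Gamma$. It is a vector bundle and fits in an exact sequence
$$0\to T_\Gamma\to\D\to\Der(k/\C)\otimes_k\oo_\Gamma\to0.$$

\begin{dfn}
Let $F\in V\otimes K$ be a form whose coefficients are algebraically independent over $\C$. A \emph{frame} for $F$ is a subsheaf $\T\subset\D$ of full rank such that $\theta\mapsto\theta F$ maps $\T$ into $V\otimes\oo_\Gamma$. Derivations act on forms coefficientwise.
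\end{dfn}

The pull back of a frame to $\Gamma'$, still denoted by $\T$, has generic fiber $\Der(L/\C)$. We measure valuations of differential forms in the exterior powers of $\T^*$.

\begin{lem}\label{lem:local}
Let $w\in\Gamma'$.
\begin{itemize}
\item[i)] If $z\in L$ has $w(z)\geq0$ and is fixed by the subgroup of index $e$ of $G_w$, then $w(z-\gamma z)\geq1/e$ for all $\gamma\in G_w$.
\item[ii)] If nonzero vectors $x_1,\ldots,x_j$ belong to a $G_w$-orbit with $e$ elements, then $w(x_1\wedge\ldots\wedge x_j)\geq j\,w(x_1)+(j-1)/e$.
\item[iii)] For $z_1,\ldots,z_j\in L$ we have $w(\dd z_1\wedge\ldots\wedge\dd z_j)\geq\sum_s w(z_s)-1$. If the $z_s$ are fixed by $G_w$ and $w(z_s)\geq0$, then $w(\dd z_1\wedge\ldots\wedge\dd z_j)\geq0$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\tau$ be a local parameter on $\Gamma$ below $w$, and expand the elements of $L$ as Puiseux series in $\tau$. In i) we have $z\in k[[\tau^{1/e}]]$, and $\gamma$ does not change the constant term. For ii) divide the vectors by a coordinate of least valuation, subtract the first from the others and use i).

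Locally $\D$ is generated by $\partial/\partial\tau$ and by derivations of $k$ acting on the coefficients of the series. The latter do not lower valuations. The former lowers them by at most $1$ and preserves $k[[\tau]]$. This gives iii).
\end{proof}

The following inequality is proved in section~\ref{sec:height}.

\begin{thm}\label{th:height}
Let $d\geq100n$, and let $\T$ be a frame for $F$ such that $\T^*$ is nef. Consider a decomposition \eqref{eq:dec} of $F$ over $L$ with $q$ conjugates under $G$. Assume that
$$\kappa:=(n+1)r-N\leq\frac N{1000n^2}.$$
Then there is a partition $\{1,\ldots,r\}=P\sqcup Q$ such that
\begin{itemize}
\item[i)] $|P|\leq120n\kappa$, the set $Q$ is not empty, and no point $[\ell_b]$ with $b\in Q$ is defined over $\C$;
\item[ii)] the powers $\ell_b^d$, $b\in Q$, are linearly independent modulo $\sum_{b\in P}\ell_b^{d-1}(V_1\otimes L)$;
\item[iii)] $\displaystyle\left(\frac d{75}-4(q-1)\right)\sum_{b\in Q}h(\ell_b)\leq-\deg\T$.
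\end{itemize}
\end{thm}

We now deduce Theorems~\ref{th:1} and~\ref{th:2}. For $d\geq100n$ we have
$$N=\prod_{s=1}^n\frac{d+s}s\geq201\cdot101^{n-1}\geq1000n^3.$$
At the minimal length $\kappa\leq n$, so the assumption on $\kappa$ is satisfied.

\begin{proof}[Proof of Theorem~\ref{th:1}]
Take a decomposition of the generic form $F$ with $\kappa\leq N/(1000n^2)$. Choose $v\in V$ such that every point $[\ell_b]$ not defined over $\C$ has nonzero derivative along the constant vector field $\partial_v$. Let $k$ be the algebraic closure of the field generated over $\C$ by the linear functions on $V$ that vanish at $v$. Let $s$ be a linear function with $s(v)=1$, and put $K=k(s)$, $\Gamma=\p^1_k$.

The constant vector fields of $V$ preserve $k$ and map $s$ to a constant, so they are regular on $\Gamma$. They map $F$ to constant forms. Hence they span a frame $\T\cong\oo_\Gamma^N$. If the decomposition has fewer than $1+d/300$ conjugates, Theorem~\ref{th:height} iii) gives $h(\ell_b)=0$ for $b\in Q$. These points are then defined over $k$, on which $\partial_v$ vanishes. By the choice of $v$ they are defined over $\C$, against i).

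For the upper bound we apply Sylvester's theorem on lines through a point. Put $M_j=\binom{n-1+j}{n-1}$. Choose linear forms $m_1,\ldots,m_{M_d}$ in $y_1,\ldots,y_n$ such that, for every $j\leq d$, the powers $m_s^j$ with $s\leq M_j$ are a basis of $\C[y_1,\ldots,y_n]_j$. The forms $y_0^{d-j}m_s^j$ with $s\leq M_j$ are then a basis of $V$. Let $V^s$ be the span of those involving $m_1,\ldots,m_s$, and let $D_s=\dim V^s/V^{s-1}$.

The power $(y_0+zm_s)^d$ lies in $V^s$. Its coordinates modulo $V^{s-1}$ are $\binom djz^j$, for $D_s$ consecutive values of $j$. By Sylvester's theorem, a general sequence with $2e$ consecutive indices $j$ is uniquely of the form $\sum_{b=1}^e\lambda_bz_b^j$. When $D_s$ is odd we first prolong the sequence by a fixed general constant. Thus from a general element of $V^s$ we can subtract a rationally determined set of $\lceil D_s/2\rceil$ powers and obtain an element of $V^{s-1}$. The latter is general, because the powers depend only on the class modulo $V^{s-1}$. Descending on $s$ we get
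$$\rho(n,d)\leq\frac{N+M_d}2=\left(1+\frac n{n+d}\right)\frac N2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
There is an isomorphism of fields from $\C$ to $k=\overline{\C(V)}$ that carries $F$ to the generic form. So we may assume that $F$ is the generic form and work over $k$. Let $\Gamma$ be the smooth projective model of a curve of genus at most $1$ in $\VSP(F,r)$. Since $r$ is minimal, the points determine the summands. Hence the generic point of $\Gamma$ gives a decomposition with $q=1$.

In genus $1$ take $\T=\D$, which is an extension of trivial bundles. In genus $0$ take $\T=\oo^{N+1}\subset\oo(2)\oplus\oo^N=\D$. These are frames, because $F$ is defined over $k$. They have degree $0$ and nef dual. By Theorem~\ref{th:height} the points $[\ell_b]$ with $b\in Q$ are defined over $k$.

Normalize one coefficient of each $\ell_b$ to be $1$, and apply to \eqref{eq:dec} a nonzero $\theta\in\Der(L/k)$. By ii) we obtain
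\begin{equation}\label{eq:P}
\sum_{b\in P}\theta(\lambda_b\ell_b^d)=0.
\end{equation}
Here $|P|\leq120n^2\leq N_{40}$. The $(n+1)r$ parameters in \eqref{eq:dec} have transcendence degree at least $N$ over $\C$. So, after discarding at most $\kappa\leq n$ of the points indexed by $P$, the others are general. At most $N_{40}$ general points impose independent conditions in degree $40$, and are therefore cut out in degree $41$. It follows that for each $b\in P$ some form of degree $41+n$ vanishes at all the other points indexed by $P$ and not at $[\ell_b]$.

Since $2(41+n)<d$, the squares of these forms show that the double points indexed by $P$ impose independent conditions in degree $d$. Dually, the sum of the spaces $\ell_b^{d-1}(V_1\otimes L)$, $b\in P$, is direct. Then every term of \eqref{eq:P} vanishes. All the points are thus constant along $\Gamma$, a contradiction.
\end{proof}

\section{Free summands}\label{sec:free}

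In sections~\ref{sec:free}--\ref{sec:height} we fix a form $F$, a frame $\T$, and a decomposition \eqref{eq:dec} over $L$ with $q$ conjugates. The other assumptions of Theorem~\ref{th:height} are in force only where stated. Put
$$\eta=\frac1{60n},\qquad a=\left\lceil\frac n2\right\rceil+1,\qquad u=n+1-a=\left\lfloor\frac n2\right\rfloor.$$
Note that $2\leq a\leq n$ and $a\geq u+1$.

After a general change of coordinates over $\C$ we may assume
\begin{equation}\label{eq:coord}
\ell_b=y_0+z_{b,1}y_1+\ldots+z_{b,n}y_n,\qquad h(1,z_{b,1})=h(\ell_b).
\end{equation}
The second condition says that the image of $\Gamma'$ under $[\ell_b]$ misses a general linear space of codimension $2$. Put $z_{b,0}=\lambda_b$. For $\theta\in\Der(L/\C)$ we have
\begin{equation}\label{eq:diff}
\theta F=\sum_{b,j}(\theta z_{b,j})f_{b,j},\qquad f_{b,0}=\ell_b^d,\quad f_{b,j}=d\cdot\lambda_b\ell_b^{d-1}y_j\ \ (j\geq1).
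\end{equation}
Observe that $h(f_{b,j})\leq d\,h(\ell_b)$.

Let $\sigma:\Der(L/\C)\to L^{(n+1)r}$ be the map $\theta\mapsto(\theta z_{b,j})$. The coefficients of $F$ are algebraically independent, so $\theta\mapsto\theta F$ is surjective. By \eqref{eq:diff} the cokernel of $\sigma$ has dimension at most $\kappa$. Let $\varepsilon_{b,j}$ be the classes of the coordinate vectors in this cokernel. We call the pair $(b,j)$ \emph{vertical} if $j=0$ or $j>a$. For $T\subset\{1,\ldots,r\}$ put
$$\psi(T)=\dim\langle\varepsilon_{b,j}:b\in T\rangle,\qquad\varphi(T)=\dim\langle\varepsilon_{b,j}:b\in T,\ (b,j)\text{ vertical}\rangle.$$

\begin{lem}\label{lem:choice}
There is a partition $\{1,\ldots,r\}=P\sqcup Q$, preserved by the stabilizer of the decomposition in $G$, such that $|P|\leq2\kappa/\eta$ and, for all $T\subset Q$,
$$\varphi(Q)-\varphi(Q\setminus T)\leq\eta|T|,\qquad\psi(Q)-\psi(Q\setminus T)\leq\eta|T|.$$
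\end{lem}
\begin{proof}
The function $\varphi(T)+\psi(T)-\eta|T|$ is submodular and invariant under the stabilizer. By submodularity, a union of sets where it attains its minimum is again such a set. Let $Q$ be the largest one. Comparison with $\{1,\ldots,r\}$ gives $\eta|P|\leq2\kappa$. Comparison with $Q\setminus T$ gives the other two inequalities, because $\varphi$ and $\psi$ are monotone.
\end{proof}

We fix this partition from now on.

\begin{dfn}
For $T\subset Q$ let $\R(T)\subset L^{(n+1)|T|}$ be the space of linear relations among the forms $\dd z_{b,j}$ with $b\in T$, modulo those with $b\in P$. We say that $T$ is \emph{free} if $\R(T)=0$. Equivalently, the $z_{b,j}$ with $b\in T$ are algebraically independent over the field $K_P=\C(z_{b,j}:b\in P)$.
\end{dfn}

The relations among all the $\dd z_{b,j}$ form the dual of the cokernel of $\sigma$. Those supported on $P\cup T$ form the annihilator of the $\varepsilon_{b,j}$ with $b\in Q\setminus T$. Therefore
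\begin{equation}\label{eq:R}
\dim\R(T)=\psi(Q)-\psi(Q\setminus T)\leq\eta|T|.
\end{equation}
In particular every subset of $Q$ with one element is free.

\begin{lem}\label{lem:weights}
Let $\alpha_b\geq0$, $b\in Q$, be real numbers with sum $\alpha$.
\begin{itemize}
\item[i)] There is a set $S$ of vertical pairs $(b,j)$, $b\in Q$, whose classes span all the vertical $\varepsilon_{b,j}$ with $b\in Q$, and such that $\sum_{(b,j)\in S}\alpha_b\leq\eta\alpha$.
\item[ii)] There is $R\subset Q$ such that $Q\setminus R$ is free and $\sum_{b\in R}\alpha_b\leq\eta\alpha$.
\end{itemize}
\end{lem}
\begin{proof}
Order $Q$ by increasing $\alpha_b$, and extract a basis from the vertical classes, proceeding in this order. For $x\geq0$ let $T_x=\{b\in Q:\alpha_b>x\}$. The number of chosen pairs with $b\in T_x$ is $\varphi(Q)-\varphi(Q\setminus T_x)\leq\eta|T_x|$. Integrating over $x$ gives i).

For ii) do the same with all the classes, and let $R$ be the set of indices $b$ that occur. Then $\psi(R)=\psi(Q)$, so $Q\setminus R$ is free by \eqref{eq:R}.
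\end{proof}

\section{The independence step}\label{sec:ind}

For $j\geq1$ consider the following subspaces of $V_j\otimes L$:
$$\M_{b,j}=\ell_b^{j-1}\langle\ell_b,y_{a+1},\ldots,y_n\rangle\quad(b\in Q),\qquad\PP_j=\sum_{b\in P}\ell_b^{j-1}(V_1\otimes L).$$
Each $\M_{b,j}$ has dimension $u$. Put $\M_j=\sum_{b\in Q}\M_{b,j}$. We say that \emph{independence holds in degree $j$} if the sum of $\PP_j$ and of the spaces $\M_{b,j}$, $b\in Q$, is direct. We are going to prove this in a degree considerably smaller than $d$. We need a classical remark on Laplace equations.

\begin{lem}\label{lem:jets}
Let $\LL$ be a space of polynomials of degree at most $t$ in $x_1,\ldots,x_n$, over a field of characteristic zero. If $t\geq2$ and $\dim\LL>N_t-N_{t-2}$, then $\LL$ generates the $2$-jets at the generic point.
\end{lem}
\begin{proof}
Otherwise $\LL$ is killed by a nonzero linear differential operator of order $s\leq2$ with rational coefficients. Place the origin at a point where the coefficients are regular and the principal symbol is a nonzero constant operator $\Delta$. Then $\Delta$ kills the lowest degree form of every element of $\LL$. These forms span a space of dimension $\dim\LL$. Since $\Delta$ maps the polynomials of degree at most $t$ onto those of degree at most $t-s$, we get $\dim\LL\leq N_t-N_{t-s}$.
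\end{proof}

\begin{pro}\label{pro:ind}
Assume $d\geq100n$ and $\kappa\leq N/(1000n^2)$. Then $Q\neq\emptyset$, and independence holds in degree $t=d-\lfloor d/(4n)\rfloor+2$.
\end{pro}
\begin{proof}
We begin with the numerical estimates. We have
$$\frac{N_{t-2}}N=\prod_{s=1}^n\left(1-\frac{\lfloor d/(4n)\rfloor}{d+s}\right)\geq\frac34.$$
By Lemma~\ref{lem:choice}, $(n+1)|P|\leq0.18N$. As $(n+1)r\geq N$, the set $Q$ is not empty. From $(n+1)r\leq1.001N$ we get $ur\leq0.51N$ and $\eta rN_2\leq0.02N$. Moreover $N_2\leq0.01N$. Hence
\begin{equation}\label{eq:room}
(n+1)|P|+(\eta r+1)N_2+ur\leq N_{t-2}.
\end{equation}

Suppose that $\mu=\sum_{b\in T}\mu_b\in\PP_t$, where $\emptyset\neq T\subset Q$ and $0\neq\mu_b\in\M_{b,t}$. We differentiate this relation to produce too many elements of $\R(T)$.

Identify the dual of $V_t\otimes L$ with the polynomials $g(x_1,\ldots,x_n)$ of degree at most $t$, in such a way that $\ell_b^t$ is the evaluation at $p_b=(z_{b,1},\ldots,z_{b,n})$. Writing $g_j=\partial g/\partial x_j$, we have
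$$\mu_b(g)=c_{b,0}\,g(p_b)+\sum_{j>a}c_{b,j}\,g_j(p_b),$$
where the $c_{b,j}\in L$ are not all zero. Let $g$ annihilate $\PP_t$ and all $\M_{b,t}$ with $b\in T$. Let $\theta$ be a derivation of $L$ that vanishes on $K_P$. The space $\PP_t$ is defined over $K_P$, so $\theta\mu\in\PP_t$. The terms of $\theta\mu_b$ involving $\theta c_{b,j}$ lie in $\M_{b,t}$. Therefore
$$0=(\theta\mu)(g)=\sum_{b\in T}\sum_{s=1}^n\mu_b(g_s)\,\theta z_{b,s}.$$
This means that the numbers $\mu_b(g_s)$ are the coefficients of a relation $\beta(g)\in\R(T)$.

Put $m=\lfloor\eta|T|\rfloor$. By \eqref{eq:R}, $\R(T)$ projects injectively on some set of at most $m$ coordinates. Removing the corresponding indices $b$ we obtain a free subset $T'\subset T$ with $|T\setminus T'|\leq m$. As $|T|>2m$, we can choose $T''\subset T'$ with $m+1$ elements.

Start from the annihilator of $\PP_t$ and run through the points of $T'$. At a point of $T''$ impose the vanishing of the $2$-jet. At a point of $T'\setminus T''$ impose the $u$ conditions $\M_{b,t}$. Since $T'$ is free, each point is generic over the field of definition of the space obtained before it. By \eqref{eq:room} this space has dimension greater than $N_t-N_{t-2}$. Then Lemma~\ref{lem:jets} shows that all these conditions are independent on the annihilator of $\PP_t$.

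Consequently, among the polynomials $g$ that annihilate $\PP_t$ and the $\M_{b,t}$ with $b\in T'$, we can prescribe arbitrarily the values
$$g_s(p_b),\quad g_{sj}(p_b)\qquad(b\in T'',\ 1\leq s\leq a<j\leq n).$$
Hence we can prescribe the $a(m+1)$ numbers $\mu_b(g_s)$ with $b\in T''$ and $s\leq a$. To annihilate also the $\M_{b,t}$ with $b\in T\setminus T'$ costs at most $um$ conditions. So the relations $\beta(g)$ span a space of dimension at least $a(m+1)-um>m$. This contradicts \eqref{eq:R}.
\end{proof}

\section{The height bounds}\label{sec:height}

Put $H=\sum_{b\in Q}h(\ell_b)$. We start with the lower bound.

\begin{pro}\label{pro:lower}
Assume that independence holds in degree $t$, with $1\leq t<d$. Then every subspace $U$ with $\M_d\subset U\subset\M_d+\PP_d$ satisfies
$$h(U)\geq u(d-t)H.$$
\end{pro}
\begin{proof}
Put $i=d-t$, and consider the pencil of maps from $V_d$ to $V_t$
$$A(z)=\frac{\partial^i}{\partial y_1^i}-z\,\frac{\partial^i}{\partial y_0^i}.$$
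It maps $\PP_d$ into $\PP_t$. On $\M_{b,d}$ it is $z_{b,1}^i-z$ times an isomorphism onto $\M_{b,t}$. We have $U=\M_d+(U\cap\PP_d)$. By independence, the rank of $A(z)$ on $U$ is the sum of its ranks on $U\cap\PP_d$ and on the $\M_{b,d}$. Therefore at $z=\zeta\in L$ this rank drops from its generic value by at least
$$m_\zeta=u\cdot|\{b\in Q:z_{b,1}^i=\zeta\}|.$$

Let $c$ be the dimension of the kernel of $A(z)$ on $U\otimes L(z)$. Choose $c$ coordinate functions of $V_d$ that are independent on this kernel, and add them to $A(z)$ as further rows. The enlarged pencil is injective on $U\otimes L(z)$. At $z=\zeta$ its kernel on $U$ has dimension at least $m_\zeta$. Choose a basis of $U$, and let $f\in L[z]$ be a nonzero maximal minor of the restricted pencil. Then $f$ is divisible by $\prod_{b\in Q}(z-z_{b,1}^i)^u$.

The enlarged pencil has complex coefficients. By the Cauchy--Binet formula, the coefficients of $f$ are $\C$-linear combinations of the Pl\"ucker coordinates of $U$. Hence, by Gauss' Lemma and \eqref{eq:coord},
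$$h(U)\geq h(f)\geq u\sum_{b\in Q}h(1,z_{b,1}^i)=uiH.\qedhere$$
\end{proof}

For the upper bound, let $\Omega\subset\T^*$ be the subbundle on $\Gamma'$ whose generic fiber is spanned by the forms $\dd z_{b,j}$ with $b\in Q$ and $1\leq j\leq a$. The inequality $a\geq2$ is essential in the next proof. This is the point where binary forms behave differently.

\begin{pro}\label{pro:upper}
Assume that independence holds in degree $t$. Then
$$-\deg\Omega\leq\bigl(a+1+4\eta t+4(q-1)\bigr)H.$$
If $Q$ is free, the term $4\eta t$ can be omitted.
\end{pro}
\begin{proof}
We divide the points $w\in\Gamma'$ into three types:
\begin{itemize}
\item[0)] $G_w$ fixes every $\ell_b$ with $b\in Q$;
\item[1)] $G_w$ permutes the set $\{\ell_b:b\in Q\}$ nontrivially;
\item[2)] $G_w$ does not preserve this set.
\end{itemize}
Let $B_1$ and $B_2$ be the sums of the $\nu_w$ over the points of type 1 and 2. For each $w$ of type 1 choose an orbit $O_w\subset Q$ with at least two elements. We first show that
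\begin{equation}\label{eq:B}
B_1\leq2tH,\qquad B_2\leq4(q-1)H.
\end{equation}

The vector $x=\bigwedge_{b\in Q}\ell_b^t$ is not zero. The difference $w(x)-t\sum_{b\in Q}w(\ell_b)$ is always nonnegative, and by Lemma~\ref{lem:local} ii) it is at least $1/2$ at the points of type 1. So $0\leq h(x)\leq tH-B_1/2$.

The form $\chi=\prod_{b\in Q}\ell_b$ has height $H$ and at most $q$ conjugates. These are monic in $y_0$, hence pairwise non proportional. For a conjugate $\chi'\neq\chi$ put
$$\delta_w(\chi')=w(\chi\wedge\chi')-w(\chi)-w(\chi')\geq0.$$
Then $\sum_w\nu_w\delta_w(\chi')=2H-h(\chi\wedge\chi')\leq2H$. At a point of type 2 the $G_w$-orbit of $\chi$ has $e\geq2$ elements, and Lemma~\ref{lem:local} ii) gives $\sum_{\chi'}\delta_w(\chi')\geq(e-1)/e\geq1/2$. This proves \eqref{eq:B}.

Apply Lemma~\ref{lem:weights} ii) to the numbers
$$\alpha_b=\sum_{w:\,b\in O_w}\frac{\nu_w}{|O_w|},$$
whose sum is $B_1$. We get $R\subset Q$ such that $Q\setminus R$ is free and $\sum_{b\in R}\alpha_b\leq\eta B_1$. If $Q$ is free we take $R=\emptyset$. Among the generators of $\Omega$ choose a basis containing all those with $b\notin R$, and let $\omega$ be its exterior product. Then $\deg\Omega=\sum_w\nu_w\,w(\omega)$.

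Fix $w$. For $b\in Q$ let $\xi_b$ be the first entry of least valuation in $(1,z_{b,1},\ldots,z_{b,a})$, so that $w(\ell_b)\leq w(\xi_b)\leq0$. Dividing the other entries by $\xi_b$ we get new affine coordinates $z'_{b,1},\ldots,z'_{b,a}$, regular at $w$. By the change of chart in $\p^a$, an exterior product of $s\leq a$ of the $\dd z_{b,j}$ is $\xi_b^{s+1}$ times a combination of products of $s$ of the $\dd z'_{b,j}$, with coefficients regular at $w$. Hence
$$w(\omega)\geq(a+1)\sum_{b\in Q}w(\ell_b)+\min_{\omega'}w(\omega').$$
Here $\omega'$ runs over the products of forms $\dd z'_{b,j}$ that contain all those with $b\in Q\setminus R$.

By Lemma~\ref{lem:local} iii), $w(\omega')\geq0$ at the points of type 0 and $w(\omega')\geq-1$ at all points. Let $w$ be of type 1, and put $e=|O_w|$, $c=|O_w\setminus R|$. If $c\geq1$, fix $b_0\in O_w\setminus R$. For the other $b\in O_w\setminus R$ and $j=1,2$, we may replace $z'_{b,j}$ by $z'_{b,j}-z'_{b_0,j}$ without changing $\omega'$. The elements $z'_{b,j}$ and $z'_{b_0,j}$ are conjugate under $G_w$ and fixed by its subgroup of index $e$. So Lemma~\ref{lem:local} i) and iii) give
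$$w(\omega')\geq\frac{2(c-1)}e-1\geq-\frac{2\,|O_w\cap R|}{e},$$
where we used $e\geq2$. The final bound holds for $c=0$ as well. Summing over $w$ we obtain
$$-\deg\Omega\leq(a+1)H+2\sum_{b\in R}\alpha_b+B_2,$$
and we conclude by \eqref{eq:B}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:height}]
Take the partition of Lemma~\ref{lem:choice} and the degree $t$ of Proposition~\ref{pro:ind}. These two results give i), since each element of $Q$ is free. Applying $(\partial/\partial y_0)^{d-t}$ to a relation in degree $d$, we see that independence in degree $t$ implies ii).

Let $\Sigma\subset\T$ be the annihilator of $\Omega$, so that $\deg\Sigma=\deg\T+\deg\Omega$. Let $U_0\subset V\otimes L$ be the generic image of the map $\Sigma\to V\otimes\oo_{\Gamma'}$ given by $\theta\mapsto\theta F$. The kernel has nonpositive degree, because $\T^*$ is nef. Therefore
$$h(U_0)\leq-\deg\T-\deg\Omega.$$

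Put $U=U_0+\M_d$. By \eqref{eq:diff} we have $U\subset\M_d+\PP_d$. Apply Lemma~\ref{lem:weights} i) with $\alpha_b=h(\ell_b)$. A linear relation among the vertical $\varepsilon_{b,j}$ with $b\in Q$ has coefficient vector $\sigma(\theta)$, for some $\theta$ in the generic fiber of $\Sigma$. By \eqref{eq:diff} the same combination of the $f_{b,j}$ lies in $U_0$. The vertical $f_{b,j}$ with $b\in Q$ span $\M_d$. Hence $U$ is spanned by $U_0$ and the $f_{b,j}$ with $(b,j)\in S$, and
$$h(U)\leq h(U_0)+\eta dH.$$
Propositions~\ref{pro:lower} and~\ref{pro:upper} now give
$$\bigl(u(d-t)-a-1-5\eta d-4(q-1)\bigr)H\leq-\deg\T.$$
Finally $u\geq n/3$, $d-t\geq d/(4n)-3$, $a+1\leq(n+5)/2$ and $5\eta\leq1/24$. Thus
$$u(d-t)-a-1-5\eta d\geq\frac d{24}-\frac{3n+5}2\geq\frac d{24}-\frac{11d}{400}\geq\frac d{75}.\qedhere$$
\end{proof}

\section{Ternary forms and proof of Theorem~\ref{th:3}}\label{sec:ternary}

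Let $n=2$, so that $a=2$ and $u=1$. The main case is $d=3j\geq6$. The minimal length is then
$$r=\frac{N+2}3=\frac{3j(j+1)}2+1\equiv1\pmod3,$$
and $\VSP(F,r)$ has dimension $2$ for the generic form $F$.

\begin{lem}\label{lem:nonunirational}
Let $d=3j\geq6$. Then $\VSP(F,r)$ has no unirational component of dimension $2$ over $k_0=\overline{\C(V)}$.
\end{lem}
\begin{proof}
A parametrization of such a component by $\p^2$ gives a decomposition of $F$ that is Galois stable over $k_0(s_1,s_2)$. Let $k$ be the algebraic closure of $k_0(s_1)$ and $K=k(s_2)$. Then $q=1$, and $\T=\D$ is a frame of degree $2$.

The field $L$ is algebraic over $\C(z_{b,j})$ and has transcendence degree $N+2=3r$. So $\sigma$ is an isomorphism, and $Q=\{1,\ldots,r\}$ is free. The inequality $r\leq N_{d-3}$ is equivalent to $d\geq6$. As the points are general, independence holds in degree $d-3$. Proposition~\ref{pro:lower} gives $h(\M_d)\geq3H$.

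On the other hand, $\theta\mapsto\theta F$ maps the generic fiber of the annihilator of $\Omega$ isomorphically onto $\M_d$. By Proposition~\ref{pro:upper},
$$h(\M_d)\leq-\deg\T-\deg\Omega\leq3H-2,$$
a contradiction.
\end{proof}

\begin{lem}\label{lem:unirational}
Let $d=3j\geq6$. If there is a canonical decomposition of length $r$, then $\VSP(F,r)$ has a unirational component of dimension $2$.
\end{lem}
\begin{proof}
Let $s:V\dashrightarrow\Sym^r\p^2$ be given by the canonical decomposition. Let $Y\subset V\times\Sym^r\p^2$ be the closure of the image of the rational map
$$(f,g)\mapsto\bigl(f,\,g^{-1}s(gf)\bigr),\qquad f\in V,\ g\in GL_3.$$
Then $Y$ is $GL_3$-invariant. Its generic fiber over $V$ is geometrically irreducible and unirational, and an open part of it lies in $\VSP(F,r)$. We have to exclude that this fiber has dimension at most $1$.

Let $A\cong(\Z/3)^2\subset PGL_3$ be generated by a cyclic permutation of the coordinates and by $\operatorname{diag}(1,\zeta,\zeta^2)$, where $\zeta$ is a primitive cube root of unity. Since $3\mid d$, these matrices define a faithful linear action of $A$ on $V$. The generic fiber $X$ of $(V\times\p^2)/A\to V/A$ is a Severi--Brauer surface over $\C(V)^A$. Its rational points are the equivariant rational maps $V\dashrightarrow\p^2$.

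We use the theorem of Koll\'ar and Szab\'o \cite[Proposition A.2]{RY}: if a finite abelian group fixes a smooth point of the source of an equivariant rational map of complex varieties, and the target is proper, then it fixes a point of the target. The group $A$ fixes $0\in V$ and no point of $\p^2$. So $X$ has no rational point, and therefore every zero-cycle on $X$ has degree divisible by $3$.

The generic fiber $Y_0$ of $Y/A\to V/A$ is a closed subvariety of $\Sym^rX$. If $\dim Y_0\leq1$, then either $Y_0$ is a rational point or its normalization is a conic. In both cases it has a point over an extension of degree at most $2$. This gives a zero-cycle of degree $r$ or $2r$ on $X$, against $r\equiv1\pmod3$.
\end{proof}

Quartics need a different argument.

\begin{lem}\label{lem:quartics}
Ternary quartics have no canonical decomposition of length $6$.
\end{lem}
\begin{proof}
We use Mukai's description \cite{Mu}, which holds over any field of characteristic zero, \cite[Theorem 2.6]{Sc}; see also \cite[Lemma 1.8]{RS}. Let $\mathcal N$ be the space of triples of alternating forms on $\C^7$, seen as skew matrices of linear forms. The Pfaffians of a general triple generate the apolar ideal of a quartic $f$, and the general quartic arises in this way, up to a scalar. The apolar schemes of length $6$ of $f$ correspond to the $3$-dimensional subspaces isotropic for the triple.

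Hence a canonical decomposition would give a rational section of $I\to\mathcal N$, where $I\subset\mathcal N\times Gr(3,7)$ is the incidence variety. The closure of the section has codimension $3$ in $I$ and degree $1$ on the general fiber.

Now $I$ is a vector bundle over $Gr(3,7)$. So its Chow group in codimension $3$ is generated by the Schubert classes $\sigma_3$, $\sigma_{2,1}$, $\sigma_{1,1,1}$. The general fiber has class $\sigma_{2,1}^3$ in the Grassmannian, and the Littlewood--Richardson rule gives
$$\sigma_3\,\sigma_{2,1}^3=4,\qquad\sigma_{2,1}^4=8,\qquad\sigma_{1,1,1}\,\sigma_{2,1}^3=2.$$
Thus every cycle of codimension $3$ has even degree on the general fiber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}]
For $d=1,\ldots,5$ the minimal lengths are $1,3,4,6,7$. The case $d=1$ is trivial, and for $d=2$ we complete the square. The conics apolar to the generic cubic form a base point free net defined over $\C(V)$, see \cite[2.5]{RS}. A general pencil in it, defined over $\C(V)$, has four distinct base points, and by apolarity they give a canonical decomposition. For $d=5$ the minimal decomposition is unique.

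The case $d=4$ is excluded by Lemma~\ref{lem:quartics}, and the case $d=3j\geq6$ by Lemmas~\ref{lem:nonunirational} and~\ref{lem:unirational}. In the remaining cases $d\geq7$ and $3\mid N$. The decompositions of length $N/3$ form an irreducible variety of dimension $N$. A rational section of its map to $V$ would make this map birational. The general form would then have a unique minimal decomposition, contrary to \cite[Theorem 1]{GM}.
\end{proof}

\begin{thebibliography}{MM2}

\bibitem[AH]{AH} J. Alexander, A. Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. 4 (1995), 201--222.

\bibitem[AA]{AA} D. Arapura, S. Archava, \emph{Kodaira dimension of symmetric powers}, Proc. Amer. Math. Soc. 131 (2003), 1369--1372.

\bibitem[CCR]{CCR} F. Campana, B. Cadorel, E. Rousseau, \emph{Hyperbolicity and specialness of symmetric powers}, J. \'Ec. polytech. Math. 9 (2022), 381--430.

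\bibitem[COV]{COV} L. Chiantini, G. Ottaviani, N. Vannieuwenhoven, \emph{On generic identifiability of symmetric tensors of subgeneric rank}, Trans. Amer. Math. Soc. 369 (2017), 4021--4042.

\bibitem[Ein]{Ein} L. Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. 94 (1988), 163--169.

\bibitem[GM]{GM} F. Galuppi, M. Mella, \emph{Identifiability of homogeneous polynomials and Cremona transformations}, J. Reine Angew. Math. 757 (2019), 279--308.

\bibitem[MM1]{MM1} A. Massarenti, M. Mella, \emph{Birational aspects of the geometry of varieties of sums of powers}, Adv. Math. 243 (2013), 187--202.

\bibitem[MM2]{MM2} A. Massarenti, M. Mella, \emph{Bronowski's conjecture and the identifiability of projective varieties}, Duke Math. J. 173 (2024).

\bibitem[Me]{Me} M. Mella, \emph{Singularities of linear systems and the Waring problem}, Trans. Amer. Math. Soc. 358 (2006), 5523--5538.

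\bibitem[Mu]{Mu} S. Mukai, \emph{Fano $3$-folds}, in Complex projective geometry, London Math. Soc. Lecture Note Ser. 179 (1992), 255--263.

\bibitem[OO]{OO} L. Oeding, G. Ottaviani, \emph{Eigenvectors of tensors and algorithms for Waring decomposition}, J. Symbolic Comput. 54 (2013), 9--35.

\bibitem[RS]{RS} K. Ranestad, F.-O. Schreyer, \emph{Varieties of sums of powers}, J. Reine Angew. Math. 525 (2000), 147--181.

\bibitem[RY]{RY} Z. Reichstein, B. Youssin, \emph{Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties}, with an appendix by J. Koll\'ar and E. Szab\'o, Canad. J. Math. 52 (2000), 1018--1056.

\bibitem[Sc]{Sc} F.-O. Schreyer, \emph{Geometry and algebra of prime Fano $3$-folds of genus $12$}, Compositio Math. 127 (2001), 297--319.

\bibitem[Vo]{Vo} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996), 200--213.

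\end{thebibliography}

\end{document}
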